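# Davies' conjecture on the Hardy constant, and rectifiability in the case of equality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hardy constant and the weak Hardy constant of every bounded domain in $\mathbb R^n$ are at most $1/4$, as conjectured by Davies in 1995. No boundary regularity is assumed. The bound is local, and its $L^p$ version holds for all $p\ge2$. We also show that a domain satisfying Hardy's inequality with constant $1/4$ has rectifiable harmonic measure. Finally, we find the largest possible $L^p$ Hardy constant of an open subset of $\mathbb R^n$, for all $n\ge 2$ and $1<p<\infty$.

## 1. Introduction

Let $n\ge2$ and let $\Omega\subsetneq\mathbb R^n$ be open and nonempty. Put $K=\mathbb R^n\setminus\Omega$ and $d(x)=\operatorname{dist}(x,K)$. The *Hardy constant* $H_p(\Omega)$ is the largest $H$ such that
$$
\int_\Omega|\nabla v|^p\ \ge\ H\int_\Omega\frac{|v|^p}{d^p},\qquad v\in C_c^\infty(\Omega).\tag{1}
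$$
The *weak Hardy constant* $H_p^w(\Omega)$ is the supremum of the $H$ for which (1) holds after some multiple of $\int|v|^p$ is added to the left side. The *local Hardy constant* $h_p(y)$ at $y\in\partial\Omega$ is the supremum of the $H$ for which (1) holds on $C_c^\infty(\Omega\cap B(y,r))$ for some $r>0$. Since $d\le r$ on $B(y,r)$,
$$H_p(\Omega)\le H_p^w(\Omega)\le h_p(y).$$
Convex domains have Hardy constant
$$c_p=\Big(\frac{p-1}{p}\Big)^p .$$

Lehrbäck [Le], extending work of Ancona, Lewis and Wannebo, showed that thickness of the boundary suffices for (1) and its weighted versions, with no smoothness. He also raised the question of optimal constants. A fractal boundary is thicker than a smooth one, so it might give a better constant.

Davies [D1] conjectured that it does not: every bounded domain should satisfy $H_2^w(\Omega)\le1/4$, and indeed $h_2(y)\le1/4$. Barbatis [Ba, Problem 2] lists this as open, and notes that even $H_2(\Omega)\le1/4$ was not known for bounded domains.

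### Previous results

- The conjectured bound is known when the boundary has a suitably regular point. See Davies [D1], Marcus–Mizel–Pinchover [MMP, Theorem 5] and Avkhadiev–Shafigullin [AS].
- If the boundary has interior Minkowski dimension $\alpha>n-2$, with two-sided volume bounds, then $H_2(\Omega)\le(2+\alpha-n)^2/4$ (Davies–Mandouvalos; see [D2]). This exceeds $1/4$ when $\alpha>n-1$.
- Robinson [Ro] proved the corresponding bound for the weak constant of uniform domains with Ahlfors regular boundary. He suggested that it might be attained by the von Koch snowflake, which would disprove the conjecture [Ro, Remark 3.6].
- Shafigullin [Sh] obtained bounds for arbitrary domains that have the correct order as $n\to\infty$.

The pointwise form of the conjecture has known exceptions for $n\ge4$ (cf. [Sh]). At the puncture of a punctured ball, $h_2=(n-2)^2/4$. We show that all exceptions come from removable sets.

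### Results

Call a set *$p$-polar* if its Sobolev $p$-capacity is zero. Let $D(y)$ be the limit, as $r\to0$, of the upper Minkowski dimension of $K\cap B(y,r)$.

**Theorem A.** *Let $p\ge2$.*

1. *If $K$ is not $p$-polar, in particular if $\Omega$ is bounded, then $H_p(\Omega)\le H_p^w(\Omega)\le c_p$.*
2. *For $y\in\partial\Omega$ we have $h_p(y)\le c_p$, unless $K\cap B(y,r)$ is $p$-polar for some $r>0$.*
3. *At every $y\in\partial\Omega$,*
$$h_p(y)\le p^{-p}\max\{p-1,\ n-p-D(y)\}^p.$$

Thus $h_2(y)\le1/4$ at every boundary point if $n\le3$, or if $\Omega$ is the interior of its closure. In general, an exception requires $D(y)<n-3$. Complements of affine subspaces show that this threshold is sharp.

Smoothness is not needed for Hardy's inequality to hold, but the inequality with constant $1/4$ forces some.

**Theorem B.** *Let $\Omega\subsetneq\mathbb R^n$ be a domain with $H_2(\Omega)\ge1/4$. Then harmonic measure on $\partial\Omega$ is absolutely continuous with respect to $\mathcal H^{n-1}$ and is carried by countably many $(n-1)$-dimensional Lipschitz graphs.*

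In particular, the von Koch snowflake has $h_2(y)<1/4$ at every boundary point (Corollary 6).

**Theorem C.**

1. *For all $n\ge2$ and $1<p<\infty$,*
$$\max_{\Omega\subsetneq\mathbb R^n}H_p(\Omega)=p^{-p}\max\{p-1,\ n-p\}^p.$$
*The maximum is attained by a half-space or by $\mathbb R^n\setminus\{0\}$.*
2. *Let $\Omega$ be bounded, $p>1$ and $\beta\le\min\{0,p-2\}$. If $\int|\nabla v|^pd^\beta\ge H\int|v|^pd^{\beta-p}$ for all $v\in C_c^\infty(\Omega)$, then $H\le((p-1-\beta)/p)^p$, the constant of a ball.*
3. *The von Koch snowflake has $H_p>c_p$ for all $p$ close to $1$. So Theorem A does not extend to all $p>1$.*

For $1<p<2$ we do not determine the exact range in which Theorem A(1) holds. By Theorem C(1), in the plane it holds for all $p\ge3/2$.

### Method

The idea is simplest for $p=2$ and $\Omega\subset B(0,R)$. If $H_2(\Omega)>1/4$, the first Dirichlet eigenfunction decays so fast at the boundary that $\lambda_1(\{d>\varepsilon\})=\lambda_1(\Omega)+o(\varepsilon)$. But the dilate $(1+\varepsilon/R)\{d>\varepsilon\}$ lies in $\Omega$, so the eigenvalue must increase at least linearly in $\varepsilon$.

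In general we use a capacitary potential and a Pohozaev identity. The decay estimate follows Agmon's weight method, as used for boundary decay by Davies [D3] and, for the $p$-Laplacian, by Fleckinger–Harrell–de Thélin [FHT]. In the case of equality, the same estimate shows that the gradient of Green's function converges along Brownian paths. An argument of F. and M. Riesz type, following Stein–Weiss [SW], then leads to rectifiability.

### Conventions

We write $B_r=B(0,r)$. Integrals involving a solution are taken over $\Omega$. We use the following standard facts [HKM, Chapter 2].

- A relatively closed subset $F$ of an open set $U$ is $p$-polar if and only if $C_c^\infty(U\setminus F)$ is dense in $W_0^{1,p}(U)$.
- Closed $p$-polar sets are Lebesgue null and do not disconnect $\mathbb R^n$.
- If $p<n$, then $\mathcal H^{n-p}$-null sets are $p$-polar.

## 2. The global bound

Inequalities of the following type appear in [FHT]. The constants are those of Burkholder's function [Bu]. We give a direct proof.

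**Lemma 1.** *Let $p\ge2$ and $\kappa=p(1-1/p)^{p-1}$. For $a,b\in\mathbb R^n$,*
$$|a+b|^p\le(p-1)^p|b|^p+\kappa|a|^{p-2}a\cdot(a+pb).$$

*Proof.* For fixed $|a|$ and $|b|$, the left side is convex in $a\cdot b$ and the right side is affine. So we may take $a$ and $b$ parallel. By homogeneity and continuity we may take $b=-1/p$ and $a=x\in\mathbb R\setminus\{1/p\}$. We must show that
$$F(x):=\frac{c_p+\kappa|x|^{p-2}x(x-1)}{|x-1/p|^p}\ge1 .$$
Differentiation gives
$$F'(x)=\frac{p\,c_p\,(|x|^{p-2}-1)}{(x-1/p)\,|x-1/p|^p}.$$
Hence $F\ge F(1)=1$ on $(1/p,\infty)$, and $F\ge F(-1)$ on $(-\infty,1/p)$. With $k=p-1\ge1$,
$$\log F(-1)=\log(2k+1)-k\log(1+2/k).$$
This vanishes at $k=1$. Since $\log(1+2/k)\le\frac1k+\frac1{k+2}$, its derivative in $k$ is at least $\frac2{2k+1}-\frac2{k^2+2k}\ge0$. ∎

Suppose that $H:=H_p(\Omega)\ge c_p$. After a translation and dilation, assume $d(0)=2$.

Let $\mathcal D$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla v\|_p$. Its elements satisfy (1), and their extensions by zero lie in $W^{1,p}_{\rm loc}(\mathbb R^n)$. Multiplication by a bounded Lipschitz function $w$ with $|\nabla w|\le C/d$ preserves $\mathcal D$.

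Let $u$ minimize $\int|\nabla u|^p$ among the functions in $\mathcal D$ that equal $1$ on $B_1$, and let $I$ be the minimum. Then $0\le u\le1$ and $0<I\le|B_2|$. Also,
$$
\int|\nabla u|^{p-2}\nabla u\cdot\nabla v=0\qquad\text{for all } v\in\mathcal D\text{ vanishing on }B_1.\tag{2}
$$

**Lemma 2.** *For $p\ge2$ and $0<\varepsilon<1$,*
$$
(H-c_p)\int_{\{\varepsilon<d<1\}}\frac{u^p}{d^{p+1}}+\frac H\varepsilon\int_{\{d\le\varepsilon\}}\frac{u^p}{d^p}\le\kappa I.
$$

*Proof.* Let $w=(\min\{1,\max\{d,\varepsilon\}\})^{-1/p}$. Then $w=1$ on $B_1$. Lemma 1 with $a=w\nabla u$ and $b=u\nabla w$ gives
$$|\nabla(uw)|^p\le(p-1)^pu^p|\nabla w|^p+\kappa|\nabla u|^{p-2}\nabla u\cdot\nabla(uw^p).$$
By (2) with $v=u(w^p-1)$, the last term integrates to $\kappa I$. Moreover,
$$(p-1)^p|\nabla w|^p\le c_p\,d^{-p-1}\mathbf 1_{\{\varepsilon<d<1\}}.$$
Now apply (1) to $uw$. ∎

**Proposition 3.** *If $p\ge2$ and $H_p(\Omega)>c_p$, then $K$ is $p$-polar.*

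*Proof.* By Lemma 2, $u^pd^{-p-1}$ is integrable on $\{d<1\}$. Hence $\int_{\{d<\varepsilon\}}(u/d)^p=o(\varepsilon)$.

Test (2) with $u\eta^p$, where $\eta=\min\{1,(2-d/\varepsilon)_+\}$. This gives Caccioppoli's inequality $\int\eta^p|\nabla u|^p\le p^p\int u^p|\nabla\eta|^p$, so
$$
\int_{\{d<\varepsilon\}}|\nabla u|^p=o(\varepsilon).\tag{3}
$$

Put $\Sigma=|\nabla u|^p\,\mathrm{Id}-p|\nabla u|^{p-2}\nabla u\otimes\nabla u$. Comparing $u$ with $u\circ(\mathrm{id}+tZ)$ shows that $\int\Sigma:DZ=0$ for all smooth vector fields $Z$ with compact support in $\Omega\setminus\overline{B_1}$. By approximation, the same holds for Lipschitz fields with compact support there.

Take $Z=(1-\eta)\varphi(|x|)x$, where $\varphi\in C_c^\infty(1,\infty)$. By (3), the term containing $\nabla\eta$ tends to zero with $\varepsilon$. Therefore
$$
\int\Big((n-p)\varphi(|x|)|\nabla u|^p+\varphi'(|x|)\frac{\Sigma x\cdot x}{|x|}\Big)=0.
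$$
The function $u$ is $C^1$ up to $\partial B_1$ from the outside [Li], and $\nabla u=-|\nabla u|x$ on that sphere. Let $\varphi$ increase to $\mathbf 1_{(1,\infty)}$. The cutoff at infinity contributes $O(\int_{\{R<|x|<2R\}}|\nabla u|^p)$, which tends to zero. We obtain
$$
(n-p)I=(p-1)\int_{\partial B_1}|\nabla u|^p.\tag{4}
$$
Testing (2) with $u$ times a radial cutoff near $\partial B_1$ gives in the same way
$$I=\int_{\partial B_1}|\nabla u|^{p-1}.$$
So the right side of (4) is positive, and $p<n$. Hölder's inequality and (4) give
$$
I^p\le|\partial B_1|\Big(\frac{n-p}{p-1}\,I\Big)^{p-1},
\qquad\text{that is,}\qquad
I\le|\partial B_1|\Big(\frac{n-p}{p-1}\Big)^{p-1}.
$$

The last number is the variational $p$-capacity of $\overline{B_1}$ in the whole of $\mathbb R^n$. Its unique minimizer is $u_0=\min\{1,|x|^{-(n-p)/(p-1)}\}$. The zero extension of $u$ is a competitor, so $u=u_0$.

Since $u_0$ is positive and locally Lipschitz, every $\zeta\in C_c^\infty(\mathbb R^n)$ satisfies $\zeta=(\zeta/u_0)u\in W_0^{1,p}(\Omega)$. Thus $K$ is $p$-polar. ∎

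## 3. Proof of Theorem A

We localize by rescaling. Write $d_{x,r}(z)=d(x+rz)/r$. If $d_{x_j,r_j}(0)$ is bounded, a subsequence of $d_{x_j,r_j}$ converges locally uniformly to $d_\infty=\operatorname{dist}(\cdot,K_\infty)$, where $K_\infty$ is closed and nonempty.

Suppose that (1) holds for functions supported in $\Omega\cap B(x_j,R_jr_j)$, with $R_j\to\infty$. Then it holds with the same constant in $\mathbb R^n\setminus K_\infty$, because any test function there is admissible for the rescaled sets when $j$ is large.

### Part 2

Suppose that (1) holds with some $H>c_p$ on $C_c^\infty(\Omega\cap B(y,2R))$. We show that $K$ is $p$-polar near $y$.

Put $A=1+|B_2|/c_p$. Let $t\in(0,1/8)$ be so small that $t^{-p}|B_1|>A$, and define
$$\Phi(x,r)=\int_{B_1}(d_{x,r}(z)+t)^{-p}\,dz .$$

**Claim.** *There is $r_0>0$ such that $\Phi<A$ on $B(y,R)\times(0,r_0)$.*

Suppose that $\Phi(x_j,r_j)=A$, with $x_j\in B(y,R)$ and $r_j\to0$. Then $d_{x_j,r_j}(0)$ is bounded, and a limit satisfies $\int_{B_1}(d_\infty+t)^{-p}=A$. By the choice of $t$, we have $K_\infty\ne\mathbb R^n$.

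By Proposition 3, $K_\infty$ is $p$-polar. Density and Fatou's lemma then extend the limiting inequality (1) to all compactly supported Lipschitz functions on $\mathbb R^n$. The function $\min\{1,(2-|z|)_+\}$ gives $\int_{B_1}d_\infty^{-p}\le A-1$, a contradiction.

So for some $r_0$, the continuous function $\Phi$ omits the value $A$ on the connected set $B(y,R)\times(0,r_0)$. For $x\in\Omega$, $\Phi(x,r)\to0$ as $r\to0$. This proves the claim.

Fix $(x,r)$ as in the claim, and let $V(s)=|\{z\in B_1:d_{x,r}(z)<s\}|$. Then
$$
A>p\int_0^\infty\frac{V(s)}{(s+t)^{p+1}}\,ds\ge p2^{-p-1}\int_t^{1/8}\frac{V(s)}{s^p}\,\frac{ds}s.
$$
Hence some $s\in[t,1/8]$ satisfies $V(s)\le Cs^p/\log\frac1{8t}$, where $C=C(n,p)$.

Take a maximal $2sr$-separated subset of $K\cap B(x,r/2)$, with $N$ points. Then $N|B_1|s^n\le V(s)$. If $t$ was chosen small enough in terms of $n$ and $p$, it follows that
$$N(4s)^{n-p}\le\tfrac12.$$
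For $x=y$ we have $N\ge1$, which forces $p<n$.

Write $\rho=r/2$. We have covered $K\cap B(x,\rho)$ by balls centered in that set, whose radii satisfy
$$\rho_i\le\rho/2,\qquad \sum_i\rho_i^{n-p}\le\tfrac12\rho^{n-p}.$$
Iterate this, starting from $B(y,\rho_0)$ with $2\rho_0<\min\{R,r_0\}$. All centers stay in $B(y,R)$. We obtain $\mathcal H^{n-p}(K\cap B(y,\rho_0))=0$, so this set is $p$-polar.

### Part 1

If $H_p^w(\Omega)>c_p$, then by part 2 the set $\partial\Omega$ is locally $p$-polar, hence $p$-polar. Its complement is then connected, so $K=\partial\Omega$ is $p$-polar.

### Part 3

The following argument is in the spirit of Koskela–Zhong [KZ]. Suppose that $c_p<H<h_p(y)$. By part 2, there is a ball $U$ centered at $y$ such that (1) holds for all Lipschitz functions compactly supported in $U$.

Apply (1) to $\zeta(d+\varepsilon)^{-a}$, where $\zeta\in C_c^\infty(U)$ and $0\le a<H^{1/p}$. This gives
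$$(H^{1/p}-a)\,\|\zeta(d+\varepsilon)^{-a-1}\|_p\le\|d^{-a}\nabla\zeta\|_p.$$
So $d^{-a}\in L^p_{\rm loc}(U)$ implies $d^{-b}\in L^p_{\rm loc}(U)$ for all $b\le a+1$. By induction from $a=0$, we get $d^{-a-1}\in L^p_{\rm loc}(U)$ for all $a<H^{1/p}$.

Near $y$, the set $\{d<\varepsilon\}$ therefore has volume $O(\varepsilon^{p+pa})$. Thus $D(y)\le n-p-pa$. Let $a\to H^{1/p}$ and then $H\to h_p(y)$. ∎

## 4. Proof of Theorem B

We use two published results.

- **[SW].** If $G$ is harmonic in an open subset of $\mathbb R^n$ with $n\ge3$, then $|\nabla G|^q$ is subharmonic for $q\ge\frac{n-2}{n-1}$. For $n=2$, $\log|\nabla G|$ is subharmonic.
- **[AHM, Theorem 1.1(a)].** Let $\omega$ be harmonic measure for a domain $\Omega\subsetneq\mathbb R^n$. Suppose that $E\subset\partial\Omega$, $\mathcal H^{n-1}(E)<\infty$ and $\omega|_E\ll\mathcal H^{n-1}$. Then $\omega$-almost all of $E$ is covered by countably many (rotated) Lipschitz graphs.

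We may assume that $K$ is not $2$-polar, since otherwise $\partial\Omega$ carries no harmonic measure. Let $X_t$ be Brownian motion with generator $\Delta$, and let $\tau$ be its exit time from $\Omega$. Then
$$\omega^x(E)=\mathbb P_x(\tau<\infty,\ X_\tau\in E).$$

### 4.1. Estimates for a fixed pole

Choose a pole and normalize it to be $0$, with $d(0)=2$. Let $G$ be the Green function with this pole, and put $\omega=\omega^0$ and $f=|\nabla G|$. Brownian motion starts at $0$, so $\mathbb E\int_0^\tau\phi(X_t)\,dt=\int G\phi$. The constants $c,C>0$ depend only on $n$.

By (1), the equilibrium measure of $\overline{B(x,d(x)/2)}$ relative to $\Omega$ has mass at least $c\,d(x)^{n-2}$. Its potential is the probability of hitting that ball before time $\tau$.

For $x=0$ this potential is the function $u$ of Section 2. Since $u(0)=1$, Harnack's inequality gives $G\le C$ on $\partial B_1$, and hence $G\le Cu$ outside $B_1$. Inequality (1), Lemma 2 and the interior gradient estimate now give, for $0<\varepsilon<1$,
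$$
\int_{\Omega\setminus B_1}\frac{G^2}{d^2}\le C,\qquad
\int_{\{d\le\varepsilon\}}\frac{G^2}{d^2}\le C\varepsilon,\qquad
f\le C\,\frac Gd\ \text{ outside }B_{1/2}.\tag{5}
$$

If $d(x)\le1/2$, the probability of hitting $\overline{B(x,d(x)/2)}$ from $0$ is at least $c\,G(x)d(x)^{n-2}$. The strong Markov property and Harnack's inequality then give, for Borel sets $E$,
$$
\omega(E)\ge c\,G(x)d(x)^{n-2}\omega^x(E)\ge c\,f(x)d(x)^{n-1}\omega^x(E).\tag{6}
$$

For $\varepsilon<1/3$, choose a smooth function $0\le\eta_\varepsilon\le1$ that equals $1$ on $\{d\le\varepsilon\}$ and $0$ on $\{d\ge3\varepsilon\}$, with $|\nabla^k\eta_\varepsilon|\le C\varepsilon^{-k}$ for $k=1,2$. Then
$$|\Delta(\eta_\varepsilon G)|\le C\varepsilon^{-2}G\,\mathbf 1_{\{\varepsilon\le d\le3\varepsilon\}}.$$
By (5),
$$
\int G\,|\Delta(\eta_\varepsilon G)|\le C\varepsilon,\qquad \int f\,|\Delta(\eta_\varepsilon G)|\le C.\tag{7}
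$$
Let $T_\varepsilon$ be the first time that $d(X_t)=\varepsilon$. Dynkin's formula for $\eta_\varepsilon G$, with Fatou's lemma, gives
$$
\mathbb E[G(X_{T_\varepsilon});\,T_\varepsilon<\infty]\le C\varepsilon.\tag{8}
$$

For $n\ge3$, write $G=\Gamma-g$, where $\Gamma$ is the fundamental solution and $g\ge0$ is harmonic in $\Omega$. Put $\theta=g(0)$. For $n=2$, put $\theta=1$.

**Lemma 4.** *The limit $Y=\lim_{t\uparrow\tau}\nabla G(X_t)$ exists almost surely. It vanishes on $\{\tau=\infty\}$, and*
$$\mathbb P(Y\ne0)\ge c\,\theta^{n-1}.$$

*Proof.* Let $0\le\zeta\le1$ be smooth, equal to $0$ on $B_{1/2}$ and to $1$ outside $B_1$. Let $\psi_R$ be a standard cutoff between $B_R$ and $B_{2R}$.

The distribution $\Delta f$ is a positive measure on $\Omega\setminus\{0\}$. Test it against $(\zeta-\eta_\varepsilon)\psi_RG$. Since $d\le CR$ on $B_{2R}$, the terms containing derivatives of $\psi_R$ are bounded by $CR^{-1}\int_{\Omega\setminus B_1}G^2d^{-2}$. The other terms are bounded by $C$, by (7) and interior estimates. Letting $R\to\infty$ and $\varepsilon\to0$, we obtain
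$$\int\zeta G\,d(\Delta f)\le C.$$

Now $\Delta(\zeta f)\le\nu:=\zeta\Delta f+C\mathbf 1_{B_1}$, and the Green potential of $\nu$ is at most $C$ at $0$. Adding this potential to $\zeta f$ gives a nonnegative superharmonic function. Let $\tau_j\uparrow\tau$ be the exit times from relatively compact subdomains that contain $\overline{B_1}$ and exhaust $\Omega$. Then
$$
\mathbb E f(X_{\tau_j})\le C.\tag{9}
$$

The function $\Delta(\zeta\nabla G)$ is bounded and supported in $\overline{B_1}$. So $(\zeta\nabla G)(X_t)$ is a continuous local martingale plus a process of integrable total variation. By (9), the local martingale is bounded in $L^1$ along the times $\tau_j$. It therefore converges. Thus $Y$ exists and $\mathbb E|Y|\le C$.

Away from time zero, $G(X_t)$ is a positive local martingale. Its quadratic variation $2\int f(X_t)^2dt$ therefore converges at $\tau$. Hence $Y=0$ on $\{\tau=\infty\}$.

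Let $n\ge3$ and $q=\frac{n-2}{n-1}$. Then $|\nabla\Gamma|^q=\gamma\Gamma$ for a constant $\gamma>0$, and $f^q=\gamma\Gamma+O(|x|)$ near $0$. So $f^q-\gamma G$ extends to a subharmonic function in $\Omega$, with value $\gamma\theta$ at $0$. It follows that $\gamma\theta\le\mathbb Ef(X_{\tau_j})^q$.

By (9), the variables $f(X_{\tau_j})^q$ are uniformly integrable. Hence
$$\gamma\theta\le\mathbb E|Y|^q\le(\mathbb E|Y|)^q\,\mathbb P(Y\ne0)^{1/(n-1)}.$$

Let $n=2$. The harmonic function $G+\frac1{2\pi}\log|x|$ is at most $C$ on $\partial B_1$, and hence at $0$. So $f^{1/2}e^{-\pi G}$ extends to a subharmonic function with value at least $c$ at $0$. The same argument gives $\mathbb E|Y|^{1/2}\ge c$, and then $\mathbb P(Y\neq0)\ge c$. ∎

**Lemma 5.** *We have $\omega\ll\mathcal H^{n-1}$. Moreover, some countable union of Lipschitz graphs has $\omega$-measure at least $\mathbb P(Y\ne0)$.*

*Proof.* **Absolute continuity.** Fix $M>0$, $\xi\in\partial\Omega$ and $r<1/2$. Let $\psi$ be a standard cutoff between $B(\xi,r)$ and $B(\xi,2r)$. Where $f\le M$,
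$$|\Delta(\psi e^{-G/r})|\le C_M\,r^{-2}e^{-G/r}\,\mathbf 1_{B(\xi,2r)}.$$
Apply Dynkin's formula to $\psi e^{-G/r}$, stopping at $\tau_j$ or when $\zeta f$ reaches $M$. Since $G(X_t)\to0$ almost surely as $t\uparrow\tau$, Fatou's lemma gives
$$
\mathbb P\Big(\sup_{t<\tau}(\zeta f)(X_t)<M,\ \tau<\infty,\ X_\tau\in B(\xi,r)\Big)
\le\frac{C_M}{r^2}\int_{B(\xi,2r)}Ge^{-G/r}\le C_M'\,r^{n-1}.
$$
By Lemma 4, the supremum is almost surely finite. So $\omega$ is an increasing limit of measures that are absolutely continuous with respect to $\mathcal H^{n-1}$.

**Positive density.** Let
$$Z=\{\xi:\ \omega(B(\xi,r))=o(r^{n-1})\text{ as }r\to0\}.$$
Fix $\delta>0$, and let $\mathcal A$ be the event $\{|Y|>\delta\}$. We show that $\mathbb P(\mathcal A,\ X_\tau\in Z)=0$.

Write $T=T_\varepsilon$. A positive continuous local martingale starting at $m$ is a time change of a standard Brownian motion run at most until it hits $0$. So its total quadratic variation exceeds $s$ with probability at most $m/\sqrt s$. By (8),
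$$\mathbb P\Big(T<\infty,\ 2\int_T^\tau f(X_t)^2dt>s\Big)\le \frac{C\varepsilon}{\sqrt s}.$$
On $\mathcal A$ we have $\tau<\infty$ and $T_\varepsilon\uparrow\tau$. Also $f(X_t)>\delta$ on $[T_\varepsilon,\tau)$ for all small $\varepsilon$. Therefore, for $L\ge1$,
$$\limsup_{\varepsilon\to0}\mathbb P(\mathcal A,\ \tau-T>L\varepsilon^2)\le\frac C{\delta\sqrt L}.$$
Brownian motion travels a distance $L\varepsilon$ within time $L\varepsilon^2$ with probability at most $C/L$. Hence
$$
\limsup_{\varepsilon\to0}\mathbb P(\mathcal A,\ |X_\tau-X_T|\ge L\varepsilon)\le\frac C{\delta\sqrt L}+\frac CL.\tag{10}
$$

For $\lambda>0$, put
$$Z_\varepsilon=\{\xi:\omega(B(\xi,2L\varepsilon))\le\lambda\varepsilon^{n-1}\}.$$
Each point of $Z$ lies in $Z_\varepsilon$ for all small $\varepsilon$. For every $x$, we have $\omega(Z_\varepsilon\cap B(x,L\varepsilon))\le\lambda\varepsilon^{n-1}$. If $d(x)=\varepsilon$ and $f(x)>\delta$, then (6) gives
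$$\omega^x(Z_\varepsilon\cap B(x,L\varepsilon))\le C\lambda/\delta.$$
Apply the strong Markov property at $T$, let $\varepsilon\to0$, and use (10). This gives
$$\mathbb P(\mathcal A,\ X_\tau\in Z)\le\frac{C\lambda}\delta+\frac C{\delta\sqrt L}+\frac CL.$$
Letting $\lambda\to0$ and $L\to\infty$ shows that this probability is zero.

Since $\delta$ was arbitrary, $\omega(\partial\Omega\setminus Z)\ge\mathbb P(Y\ne0)$. The set $\partial\Omega\setminus Z$ is the union over $k$ of the sets where the upper $(n-1)$-density of $\omega$ exceeds $1/k$. Each of these has finite $\mathcal H^{n-1}$ measure, so [AHM] applies to it. ∎

### 4.2. From positive measure to full measure

Fix a pole, and choose a countable union $\mathcal R$ of Lipschitz graphs with maximal harmonic measure. Harmonic measures with different poles have the same null sets, so $\mathcal R$ is maximal for every pole. Put
$$w(x)=\mathbb P_x(\tau=\infty\ \text{ or }\ X_\tau\in\mathcal R).$$
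It suffices to prove that $\inf_\Omega w>0$. Indeed, by Lévy's zero–one law, $w(X_{\tau_j})$ converges to the indicator of this event, so the event then has probability one.

Let $\theta(x)$ be the value of $\theta$ when $x$ is the pole and the domain is normalized as in Section 4.1. Lemmas 4 and 5 give
$$
w(x)\ge c\,\theta(x)^{n-1}.\tag{11}
$$
This finishes the proof for $n=2$.

Let $n\ge3$. We show that where $\theta$ is small, Brownian motion tends to move away from $K$.

Use the normalization of Section 4.1. For large $L$, put $\varepsilon=L^{-n}$ and $s=L^{1/4}$. Let $S$ be the first time that $d(X_t)\notin(\varepsilon,s)$, and let $\sigma$ be the exit time from $B_L$.

By (8) and the harmonicity of $g\ge0$, we have $\mathbb E[\Gamma(X_{T_\varepsilon});T_\varepsilon<\infty]\le C\varepsilon+\theta$. Hence
$$
\mathbb P(T_\varepsilon<\sigma)\le CL^{n-2}(\varepsilon+\theta).\tag{12}
$$

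For $R\ge1$, let $\psi$ be a standard cutoff that equals $1$ on $B_{2R}\setminus B_R$ and is supported in $B_{4R}\setminus B_{R/2}$. By (1), the harmonicity of $G$ and the bound $G\le\Gamma$,
$$
\int\frac{\psi^2G^2}{d^2}\le4\int|\nabla(\psi G)|^2=4\int G^2|\nabla\psi|^2\le CR^{2-n}.
$$
By Cauchy–Schwarz, the integral of $G$ over $(B_{2R}\setminus B_R)\cap\{d<s\}$ is at most $CsR$. Summing over dyadic $R$ gives
$$\mathbb E(\sigma\wedge S)\le\int_{B_L\cap\{d<s\}}G\le CL^{5/4}.$$
It follows that
$$
\mathbb P(\sigma\le S)\le\mathbb P(\sigma\le L^{3/2})+\mathbb P(\sigma\wedge S>L^{3/2})\le CL^{-1/4}.
$$
Together with (12), this gives
$$\mathbb P(S<\infty,\ d(X_S)=\varepsilon)\le CL^{-1/4}+CL^{n-2}\theta .$$

Choose $L$ large and then $\theta_0>0$ small, both depending only on $n$. We can arrange that this probability is at most $\frac1{8n}$ when $\theta<\theta_0$, and that
$$
\Big(1-\frac1{8n}\Big)\log\frac s2>\frac1{8n}\log\frac2\varepsilon.\tag{13}
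$$

Now start from any $x\in\Omega$. Put $S_0=0$, and let $S_{k+1}$ be the first time after $S_k$ that $d(X_t)/d(X_{S_k})$ leaves $(\varepsilon/2,s/2)$. Whenever $\theta(X_{S_k})<\theta_0$, the next step is downward with conditional probability at most $\frac1{8n}$. By (13) and the law of large numbers for bounded martingale differences, almost surely one of the following occurs:

- some $S_k$ is infinite;
- $d(X_{S_k})\to\infty$;
- $\theta(X_{S_k})\ge\theta_0$ for some $k$.

In the first two cases, $\tau=\infty$. In the third, apply (11) and the strong Markov property at the first such $k$. We conclude that $w(x)\ge\min\{1,c\,\theta_0^{n-1}\}$, which proves Theorem B. ∎

**Corollary 6.** *The von Koch snowflake has $h_2(y)<1/4$ at every boundary point $y$. In particular, its weak Hardy constant is less than $1/4$.*

*Proof.* Every blow-up of the snowflake curve is a locally finite union of similar copies of the Koch arc, so it contains no segment.

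It follows that the Koch arc meets each Lipschitz graph in a set of zero length. Otherwise, choose a density point of the intersection at which the graph has a tangent. A blow-up at that point would contain a line.

Suppose that $h_2(y)\ge1/4$, and blow up the domain at $y$. The snowflake has interior and exterior corkscrews, so the limit open set is nonempty and its complement has interior points. Each of its components has Hardy constant at least $1/4$. The boundary of such a component meets every Lipschitz graph in zero length, contrary to Theorem B. ∎

## 5. Proof of Theorem C

For $p\ge1$ and $s\in\mathbb R$, put
$$
\Lambda(p,s)=p\,\inf_v\left(\frac{\int|\nabla v|^pd^{p-s}}{\int|v|^pd^{-s}}\right)^{1/p},
$$
where $v$ ranges over the nonzero Lipschitz functions with compact support in $\Omega$. Thus $H_p(\Omega)=(\Lambda(p,p)/p)^p$. We have
$$
\Lambda(q,s)\le\Lambda(p,s)\quad\text{for }q\le p,\qquad|\Lambda(p,s)-\Lambda(p,s')|\le|s-s'|.\tag{14}
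$$
The first inequality is the substitution used in [Le]: apply the $(q,s)$ inequality to $|v|^{p/q}$, then use Hölder's inequality. For the second, replace $v$ by $v\,d^{(s'-s)/p}$ and use Minkowski's inequality.

In the plane we need one more estimate. It uses the logarithmic gradient integral from the work of Carleson and Jones–Wolff [JW] on the dimension of harmonic measure.

**Lemma 7.** *If $n=2$, then $\Lambda(2,3/2)\le1/2$.*

*Proof.* Suppose that $\int|\nabla v|^2d^{1/2}\ge H\int v^2d^{-3/2}$ with $H>1/16$.

The best constant for the punctured plane is $1/16$. So there is $M$ such that every annulus $\{r<|x-\xi|<Mr\}$, with $\xi\in K$ and $r>0$, meets $K$. Otherwise, rescalings of $K$ would converge to a point. Thus $K\cup\{\infty\}$ is uniformly perfect, and hence regular for the Dirichlet problem [Po].

Let $G$ be a Green function of a component of $\Omega$. It tends to zero at the boundary and at infinity. Its level curves are therefore compact, and $\int_{\{G=t\}}|\nabla G|\,ds=1$. Put
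$$m(t)=\int_{\{G=t\}}|\nabla G|\log|\nabla G|\,ds.$$
For nonnegative $\phi\in C_c^\infty(0,\infty)$, the coarea formula and subharmonicity give
$$\int\phi''m\,dt=\int\Delta(\phi(G))\log|\nabla G|\ge0.$$
So $m$ agrees almost everywhere with a convex function. The expansion of $G$ at its pole shows that $m(t)-2\pi t$ has a finite limit as $t\to\infty$. Hence $m\ge-C$. In this proof, constants may depend on $G$.

The interior gradient estimate gives $d\le CG/|\nabla G|$ on $\{0<G<2\}$. Therefore
$$
\int_{\{G=t\}}|\nabla G|\log d\,ds\le\log t+C\qquad\text{for a.e. }t\in(0,2).\tag{15}
$$

Fix a smooth function $\chi\geq 0$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For small $\varepsilon$, put
$$
\gamma(t)=\chi(t)^2\cdot\begin{cases}0,&t\le\varepsilon,\\ (t-\varepsilon)^2/(2\varepsilon),&\varepsilon\le t\le2\varepsilon,\\ t-3\varepsilon/2,&t\ge2\varepsilon.\end{cases}
$$
Let $b=\sqrt\gamma$ and $v=b(G)d^{-1/4}$. Expanding $|\nabla v|^2$ and integrating by parts, we find
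$$
\begin{aligned}
\Big(H-\frac1{16}\Big)\int\frac{\gamma(G)}{d^2}
&\le\int\Big(|\nabla b(G)|^2-\frac14\nabla\gamma(G)\cdot\nabla\log d\Big)\\
&=\int\Big(b'(G)^2+\frac14\gamma''(G)\log d\Big)|\nabla G|^2 .
\end{aligned}
$$
By the coarea formula, the first term on the right contributes $\frac14\log\frac1\varepsilon+O(1)$. By (15), the second contributes at most $\frac14\log\varepsilon+O(1)$. So the right side is bounded above as $\varepsilon\to0$. But
$$\int\frac{\gamma(G)}{d^2}\ge c\int_0^2\frac{\gamma(t)}{t^2}\,dt\to\infty,$$
a contradiction. ∎

**Part 1.** For $p\ge2$, the upper bound follows from Theorem A(3). Let $1<p<2$. If $n\ge3$, then (14) and the case $p=2$ give
$$\Lambda(p,p)\le\Lambda(2,p)\le\Lambda(2,2)+2-p\le n-p.$$
If $n=2$, then (14) and Lemma 7 give
$$\Lambda(p,p)\le\Lambda(2,p)\le\tfrac12+|p-\tfrac32|=\max\{p-1,\,2-p\}.$$
The classical values of $\Lambda(p,p)$ for a half-space and for $\mathbb R^n\setminus\{0\}$ are $p-1$ and $|n-p|$, so the bound is attained.

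**Part 2.** Put $s=p-\beta\ge\max\{p,2\}$. By (14) and Theorem A(1),
$$\Lambda(p,s)\le\Lambda(s,s)\le s-1.$$

**Part 3.** The snowflake is a uniform domain whose boundary is Ahlfors regular of dimension $\lambda=\log4/\log3>1$.

Let $v\in C_c^\infty(\Omega)$, $x\in\Omega$ and $\xi\in\partial\Omega\cap B(x,2d(x))$. Put $B^x=B(x,d(x)/2)$. Apply the $L^1$ Poincaré inequality along a chain of Whitney balls from $B^x$ to $\xi$, as in [Le, Section 3]. This bounds the absolute value of the mean of $v$ on $B^x$ by $C\int|\nabla v|/d$, where the integral is over
$$\{z\in\Omega:\ |z-\xi|\le Cd(z),\ |z-x|\le Cd(x)\}.$$
Average in $\xi$ with respect to $\mathcal H^\lambda$, and add the usual potential estimate on $B^x$. We get
$$
|v(x)|\le C\int_{B^x}\frac{|\nabla v(z)|}{|x-z|}\,dz+\frac C{d(x)^\lambda}\int_{\{|z-x|\le Cd(x)\}}|\nabla v(z)|\,d(z)^{\lambda-1}dz .
$$

Divide by $d(x)$ and integrate in $x$. The first term contributes at most $C\int|\nabla v|$, since $d(x)$ and $d(z)$ are comparable there. In the second term, $d(x)\ge c(|x-z|+d(z))$. Since $\lambda>1$,
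$$\int_{\mathbb R^2}(|x-z|+d(z))^{-\lambda-1}dx=C\,d(z)^{1-\lambda}.$$
Hence $\int|v|/d\le C\int|\nabla v|$, that is, $\Lambda(1,1)>0$. By (14),
$$\Lambda(p,p)\ge\Lambda(1,p)\ge\Lambda(1,1)-(p-1)>p-1$$
whenever $1<p<1+\Lambda(1,1)/2$. ∎

## References

[AHM] J. Azzam, S. Hofmann, J. M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa, A. Volberg, *Rectifiability of harmonic measure*, Geom. Funct. Anal. 26 (2016), 703–728.

[AS] F. G. Avkhadiev, I. K. Shafigullin, *Sharp estimates of Hardy constants for domains with special boundary properties*, Russian Math. 58:2 (2014), 58–61.

[Ba] G. Barbatis, *The Hardy constant: a review*, arXiv:2311.08017.

[Bu] D. L. Burkholder, *Explorations in martingale theory and its applications*, Lecture Notes in Math. 1464, Springer, 1991, 1–66.

[D1] E. B. Davies, *The Hardy constant*, Quart. J. Math. Oxford 46 (1995), 417–431.

[D2] E. B. Davies, *A review of Hardy inequalities*, arXiv:math/9809159.

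[D3] E. B. Davies, *Sharp boundary estimates for elliptic operators*, Math. Proc. Cambridge Philos. Soc. 129 (2000), 165–178.

[FHT] J. Fleckinger, E. M. Harrell II, F. de Thélin, *Boundary behavior and estimates for solutions of equations containing the $p$-Laplacian*, Electron. J. Differential Equations 1999, No. 38.

[HKM] J. Heinonen, T. Kilpeläinen, O. Martio, *Nonlinear Potential Theory of Degenerate Elliptic Equations*, Oxford University Press, 1993.

[JW] P. W. Jones, T. H. Wolff, *Hausdorff dimension of harmonic measures in the plane*, Acta Math. 161 (1988), 131–144.

[KZ] P. Koskela, X. Zhong, *Hardy's inequality and the boundary size*, Proc. Amer. Math. Soc. 131 (2003), 1151–1158.

[Le] J. Lehrbäck, *Weighted Hardy inequalities beyond Lipschitz domains*, Proc. Amer. Math. Soc. 142 (2014), 1705–1715.

[Li] G. M. Lieberman, *Boundary regularity for solutions of degenerate elliptic equations*, Nonlinear Anal. 12 (1988), 1203–1219.

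[MMP] M. Marcus, V. J. Mizel, Y. Pinchover, *On the best constant for Hardy's inequality in $\mathbb R^n$*, Trans. Amer. Math. Soc. 350 (1998), 3237–3255.

[Po] Ch. Pommerenke, *Uniformly perfect sets and the Poincaré metric*, Arch. Math. 32 (1979), 192–199.

[Ro] D. W. Robinson, *The weighted Hardy constant*, arXiv:2103.07848.

[Sh] I. K. Shafigullin, *Lower bound for the Hardy constant for an arbitrary domain in $\mathbb R^n$*, Ufa Math. J. 9:2 (2017), 102–108.

[SW] E. M. Stein, G. Weiss, *On the theory of harmonic functions of several variables I*, Acta Math. 103 (1960), 25–62.
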